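\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\pr}{\mathfrak p}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}

\title{Repulsion raises the critical temperature\\ of a dense lattice Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on-site repulsion raises the critical temperature for Bose--Einstein condensation in the Bose--Hubbard model at high density, in the thermodynamic limit and in all dimensions $d\ge3$. For $d=3$ the relative shift is bounded above and below by constant multiples of the mean-field coupling, when this coupling is small. The result rests on a mean-field limit that is uniform in the volume and holds through the phase transition: at every distance, the one-particle density matrix lies between the two-point functions of two classical $|\phi|^4$ theories with arbitrarily close parameters. Hence the quantum phase diagram converges to the classical one. We then show that the classical density has no jump at the transition, and that its critical value is strictly below that of the free field.
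\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Bosons with on-site repulsion $U>0$ on the torus $\Lambda=(\Z/L\Z)^d$, with $L\ge4$ even, are described by the Bose--Hubbard Hamiltonian
\begin{equation}\label{H}
H=\sum_{x,y}a_x^*(-\Delta+\kappa)_{xy}a_y+\frac U2\sum_x n_x^2,\qquad n_x=a_x^*a_x,
\end{equation}
where $-\kappa\in\R$ is the chemical potential. Let $\cE(k)=2\sum_j(1-\cos k_j)$, and let $\int\dd k$ be the normalized integral over $[-\pi,\pi]^d$. For $d\ge3$ the ideal gas at density $\rho$ condenses below the temperature $T_c^0(\rho)$ defined by $\rho=\int\dd k\,(e^{\cE(k)/T}-1)^{-1}$.

Does repulsion raise or lower this temperature? The question goes back to Lee and Yang \cite{LY}, and for four decades the predictions disagreed on both the sign and the order of the shift; see the account in \cite{SU}. Baym, Blaizot, Holzmann, Lalo\"e and Vautherin \cite{Baym} argued that the transition is governed by a classical $|\phi|^4$ field, so that for $d=3$ the shift is linear in the interaction. Its coefficient is not accessible to perturbation theory. Simulations of the classical field find it to be positive \cite{AM,KPS}.

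The rigorous results on the shift are upper bounds. For the dilute continuum gas, Seiringer and Ueltschi \cite{SU} bounded it by the square root of the predicted order, and Nam, Nguyen, Stuhl and Suhov \cite{NNSS} recently improved the constant. A positive linear shift is known within the Bogoliubov approximation \cite{NRS}. A lower bound for the actual gas requires a proof of condensation in the thermodynamic limit at a temperature where the ideal gas does not condense. Condensation is known for hard-core lattice bosons at half filling, by reflection positivity \cite{DLS,KLS}, and a recent preprint \cite{OAI} proves it for dilute hard spheres at some positive temperature. Neither approach gives the sign of the shift.

The reduction to a classical field was made rigorous by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS1} and by Lewin, Nam and Rougerie \cite{LNR}, and was extended to local interactions in \cite{FKSS3,NZZ}. These results concern a fixed torus or trap, where there is no sharp transition. On the lattice, \cite{FKSS2} reaches infinite volume, but only in the region where a cluster expansion converges, far from the transition. The authors of \cite{FKSS1} expressed the hope that the mean-field limit would help in understanding condensation.

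In this paper we show, for \eqref{H}, that the mean-field limit controls the infinite system on both sides of the transition, and we use this to determine the sign and the order of the shift. To our knowledge this is the first proof that a short-range repulsion raises the critical temperature in the thermodynamic limit. Our regime is $\rho\to\infty$ with $\lambda=U\rho$ fixed. We do not treat the continuum gas or the limit $U\to0$ at fixed $\rho$, and we do not prove that the linear coefficient has a limit as $\lambda\to0$.

\subsection{Quantum many-body system}
At temperature $T$ we set $\nu=1/T$ and $g=UT$. Then
\[
\frac HT=-\nu\sum_x\sum_{y\sim x}a_x^*a_y+\sum_xV(\nu n_x),\qquad V(u)=(\kappa+2d)u+\frac g2u^2 .
\]
The mean-field limit is $\nu\to0$ with $\kappa$ and $g$ fixed. We define
\[
Z_\nu=\nu^{|\Lambda|}\Tr e^{-H/T},\qquad \Gamma_L(x,y)=\frac{\Tr a_x^*a_y\,e^{-H/T}}{\Tr e^{-H/T}} .
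\]
The condensate density is $|\Lambda|^{-2}\sum_{x,y}\Gamma_L(x,y)$. We say that the gas \emph{condenses} if this quantity has a positive limit inferior as $L\to\infty$, and that it is \emph{normal} if it tends to zero. The gas \emph{at density $\rho$} is obtained by choosing $\kappa=\kappa_L$ so that $\Gamma_L(0,0)=\rho$.

\subsection{Classical field theory}
The classical theory is the probability measure on $\mathbb C^\Lambda$ proportional to
\begin{equation}\label{cl}
\prod_{\{x,y\}:\,x\sim y}e^{2\re\bar\phi_x\phi_y}\prod_xe^{-V(|\phi_x|^2)}\frac{\dd\phi_x}\pi .
\end{equation}
Its two-point function is $\gamma_L^{\kappa,g}(x,y)=\av{\bar\phi_x\phi_y}$, its density is $\varrho_L=\gamma_L(0,0)$, and its order parameter is $M_L=|\Lambda|^{-2}\sum_{x,y}\gamma_L(x,y)$. The pressure $\pr_L$ is $|\Lambda|^{-1}$ times the logarithm of the total mass of \eqref{cl}. It converges to a convex function $\pr(\kappa,g)$, which is the same for free boundary conditions. We write $\varrho(\kappa,g)=-\partial_\kappa\pr$ where the derivative exists. For $d\ge3$ let
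\[
\varrho_0=\int\frac{\dd k}{\cE(k)},\qquad \kappa_c(g)=\sup\{\kappa:\liminf\nolimits_LM_L>0\},\qquad\varrho_c(g)=\varrho(\kappa_c(g),g).
\]
The function $\kappa_c$ is finite and nonincreasing. Corollary \ref{diff} shows that $\varrho_c$ is well defined.

\subsection{Results I: the mean-field limit in infinite volume}

\begin{theorem}[Uniform comparison]\label{T1}
Let $d\ge1$ and $\delta>0$, and let $\mathcal K\subset\R\times(\delta,\infty)$ be compact. There is $\nu_0>0$ such that for all $\nu\le\nu_0$, all $(\kappa,g)\in\mathcal K$, all $L$ and all $x,y$,
\[
(1-\delta)\,\gamma_L^{\kappa+\delta,g+\delta}(x,y)\le\nu\,\Gamma_L(x,y)\le(1+\delta)\,\gamma_L^{\kappa-\delta,g-\delta}(x,y).
\]
\end{theorem}

There is no additive error, so long-range order, exponential decay and power-law lower bounds all pass from the classical theory to the gas. For instance, when $d=2$ the boundary of the region of exponential decay converges to its classical counterpart. For $d\ge3$ we obtain the critical density.

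\begin{theorem}[Critical density]\label{T2}
Let $d\ge3$. The one-sided limits $\varrho_c(g-)\le\varrho_c(g+)$ exist for all $g>0$, and they agree outside a countable set. Let $\varrho,g>0$, and suppose that $\nu$, $|\nu\rho-\varrho|$ and $|UT-g|$ are small enough, depending on $\varrho$ and $g$. Then the gas at density $\rho$ condenses if $\varrho>\varrho_c(g+)$, and is normal if $\varrho<\varrho_c(g-)$.
\end{theorem}

\subsection{Results II: the shift of the critical temperature}

\begin{theorem}[Classical shift]\label{T3}
For $d\ge3$, the difference $\varrho_0-\varrho_c(g)$ is bounded below by a positive constant on every compact subset of $(0,\infty)$. For $d=3$ there are constants $c,C>0$ such that
\[
cg\le\varrho_0-\varrho_c(g)\le Cg\qquad(0<g\le1).
\]
\end{theorem}

\begin{theorem}[Repulsion raises the critical temperature]\label{T4}
Let $d\ge3$, and consider the gas at density $\rho$ with $U=\lambda/\rho$ and $T=\vartheta\,T_c^0(\rho)$.
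\begin{enumerate}
\item[(i)] For every $\lambda>0$ there is $\vartheta_\lambda>1$ with the following property. For every $\vartheta_0>0$ and all large enough $\rho$, the gas condenses for all $\vartheta\in[\vartheta_0,\vartheta_\lambda]$.
\item[(ii)] For $d=3$ there are $c,C,\lambda_0>0$ such that for $\lambda\le\lambda_0$ one can take $\vartheta_\lambda=1+c\lambda$. Moreover, for all large enough $\rho$ the gas is normal for all $\vartheta\in[1+C\lambda,2]$.
\end{enumerate}
\end{theorem}

\subsection{Strategy of proof}
The gas is not known to be reflection positive or to satisfy Ginibre's inequality. We compare it directly with the classical theory, which has both properties. Expanding in the hopping writes the two partition functions as sums over the same configurations of jumps. The weights at a site are close, but the quantum weight depends on the times of the jumps.

The two bounds in Theorem \ref{T1} use different features of this expansion. For the lower bound we use that the quantum weights are positive. We split off a classical part and are left with rare defects, which by Ginibre's inequality do no more harm than vacancies. For the upper bound we use time reversal symmetry. It makes the gas a mixture of classical spin systems with small real perturbations, and we show that the positivity behind Ginibre's inequality survives such perturbations.

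To pass from the chemical potential to the density we must exclude a jump of the classical density at $\kappa_c$. We couple a replica on each side of the transition, as Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} did for the Ising model, and use a counting argument in the spirit of Kesten's pattern theorem \cite{Kes}. Finally, the infrared bound gives $\varrho_c\le\varrho_0$. Near equality would force the field to be almost Gaussian, by a quantitative form of the Jost--Schroer theorem \cite{SW}. This contradicts a localized skeleton inequality at length scale $1/g$.

\subsection{Outline of the paper}
Section \ref{s:prel} collects tools, and Section \ref{s:rep} sets up the expansion. Theorem \ref{T1} is proved in Section \ref{s:mf}. Sections \ref{s:jump} and \ref{s:crit} concern the classical theory only and prove Theorem \ref{T3}. Section \ref{s:end} deduces Theorems \ref{T2} and \ref{T4}.

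\section{Preliminaries}\label{s:prel}

\subsection{Basic notations}
Unless stated otherwise, $(\kappa,g)$ ranges over a compact set. Constants $C,c>0$ may depend on this set, on $d$ and on $\delta$, but never on the volume. We write $\phi=re^{i\theta}$ and
\[
\mu^{\kappa,g}(\dd r)=2re^{-V(r^2)}\,\dd r,\qquad m^{\kappa,g}(k)=\int r^{2k}\,\mu^{\kappa,g}(\dd r).
\]
Angular measures are normalized. A \emph{ferromagnet} is a probability measure proportional to $\prod_{e=xy}e^{2J_e\re\bar\phi_x\phi_y}\prod_x\mu(\dd r_x)\,\dd\theta_x$ on a finite graph, with $0<J_e\le1$ and any single-site measure $\mu$.

\subsection{Classical inequalities}
Ginibre's inequality \cite{Gin,Dun} states that in a ferromagnet any two monomials $P,P'$ in $\phi,\bar\phi$ satisfy
\begin{equation}\label{gin}
\av P\ge0,\qquad\av{\re P\,\re P'}\ge\av P\av{P'} .
\end{equation}
Hence $\av P$ increases with $J$, $-\kappa$ and $-g$. Conditionally on the radii, $\av{\cos(\theta_x-\theta_y)}$ is nonnegative and increases with $J$ and $r$.

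We use Holley's criterion \cite{Hol} in the following form. Let $f$ and $f'$ be positive probability densities on $(0,\infty)^{\Lambda}$ and $(0,R)^{\Lambda}$, with $R\le\infty$. If $\partial_x\log f(r)\ge\partial_x\log f'(r')$ whenever $r\ge r'$ and $r_x=r'_x$, then they have a coupling with $r\ge r'$. In particular, the radii of a ferromagnet increase stochastically with $J$.

Put $F_x=(\kappa+g|\phi_x|^2)\phi_x$. Integration by parts gives the Schwinger--Dyson equation
\begin{equation}\label{SD}
\av{(-\Delta\phi_x+F_x)\,O}=\av{\partial O/\partial\bar\phi_x}.
\end{equation}
On the torus, the choice $O=r_x^{2j}\bar\phi_x$ and H\"older's inequality give $g\av{r^{2j+4}}\le-\kappa\av{r^{2j+2}}+(j+1)\av{r^{2j}}$. Thus all moments are bounded uniformly in $L$, and by \eqref{gin} also on subgraphs.

The infrared bound \cite{FSS} states that $0\le\hat\gamma_L(k)\le1/\cE(k)$ for $k\ne0$. For $d\ge3$ and a cube $B$ of side $b$ it gives
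\begin{equation}\label{box}
M_L\le|B|^{-2}\sum_{x,y\in B}\gamma_L(x,y)\le M_L+Cb^{2-d}\qquad\text{for large }L.
\end{equation}
By \eqref{gin}, $\varrho_L\to\infty$ as $\kappa\to-\infty$, uniformly in $L$, and $\gamma_L\le(-\Delta+\kappa)^{-1}$ for $\kappa>0$. Therefore $-\infty<\kappa_c\le0$.

\subsection{Two replicas}
We parametrize two fields on the same graph as $\phi=re^{i(\alpha-\beta)}$ and $\phi'=r'e^{i(\alpha+\beta)}$, with $\alpha,\beta$ uniform. For $e=xy$ we put $\alpha_e=\alpha_x-\alpha_y$. We write $A\succeq0$ if $A(\alpha,\beta)$ is a positive semidefinite kernel. This property is stable under pointwise products and implies $\int A\,\dd\alpha\,\dd\beta\ge0$. We have
\begin{equation}\label{cs}
u\cos(\alpha-\beta)\pm u'\cos(\alpha+\beta)=(u\pm u')\cos\alpha\cos\beta+(u\mp u')\sin\alpha\sin\beta .
\end{equation}
For $u=r_xr_y$ and $u'=r_x'r_y'$, both $u+u'$ and $u-u'$ are polynomials in the variables $r\pm r'$ with nonnegative coefficients. Call a measure on pairs $(r,r')$ \emph{ordered} if it gives a nonnegative integral to $(r-r')^i(r+r')^j$ for all $i,j\ge0$. Expanding with \eqref{cs} gives Wells' inequality \cite{BLP}: if $\mu\otimes\mu'$ is ordered, then the two-point function for $\mu$ dominates the one for $\mu'$.

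For $K=(K_e)$ let $W_K(\theta)=\prod_ee^{K_e\cos\theta_e}$. The kernel $W_K(\alpha-\beta)$ is positive semidefinite and increases with $K$. Let $I_n$ denote the modified Bessel functions.

\begin{lemma}\label{bessel}
(i) If $0\le K'\le K$ and $n=(n_e)$ is an integer vector, then
\[
\pm W_{K'}(\alpha-\beta)\cos(n\cdot(\alpha+\beta))\preceq W_K(\alpha-\beta)\prod_e\frac{I_0(K_e)}{I_{n_e}(K_e)} .
\]
(ii) For a single edge with $0\le K'\le\frac18\min(K,1)$ we have $W_K(\alpha-\beta)W_{K'}(\alpha+\beta)\succeq\frac12W_K(\alpha-\beta)$.
\end{lemma}

\begin{proof}
Let $O_N(j)=\int\cos^N\!\alpha\,\cos(j\alpha)\,\dd\alpha$. By \eqref{cs}, at argument $K$ we have $I_jI_n=\sum_N\frac{(2K)^N}{N!}O_N(j+n)O_N(j-n)$. Cauchy--Schwarz gives $I_jI_n\le I_0\sqrt{I_{j+n}I_{j-n}}$. Treat the edge variables as independent. In the Fourier basis, $W_{K'}(\alpha-\beta)e^{in\cdot(\alpha+\beta)}$ has the entry $\prod_eI_{j_e}(K_e')$ at position $(j+n,j-n)$, and $W_K(\alpha-\beta)$ is diagonal. Since $I_j(K')\le I_j(K)$, a second use of Cauchy--Schwarz proves (i).

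For (ii), factor out $W_{K-8K'}(\alpha-\beta)$ to reduce to $K=8K'\le1$. Expand $W_{K'}$ in a Fourier series and use (i) together with $I_0(K')\ge1$, $I_n(K')\le8^{-|n|}I_n(K)$ and $\frac27I_0(1)<\frac12$.
\end{proof}

\subsection{Shearer's measure}
A \emph{polymer} is a nonempty connected set of vertices. A family of polymers is \emph{compatible} if no two of them overlap or are adjacent. There is $\zeta>0$, depending only on the maximal degree of the graph, and a random compatible family $\cX$ such that
\begin{equation}\label{shearer}
\P(\cX\supset\cX')=\prod_{X\in\cX'}\zeta^{|X|}\quad\text{for every compatible }\cX'.
\end{equation}
Indeed, by inclusion--exclusion $\P(\cX=\cX')$ must be the right side times a polymer partition function with activities $-\zeta^{|X|}$. This is positive for small $\zeta$ by the Koteck\'y--Preiss criterion \cite{KP}. The construction is due to Shearer; see \cite{SS}. It works equally for polymers confined to a given set of vertices.

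\section{Jump representation of the quantum many-body system}\label{s:rep}

\subsection{Networks}
Consider a graph of degree at most $2d+1$ with couplings $0<J_e\le1$. A configuration assigns to each directed edge $e$ a number $N_e$ of jumps, with times in $[0,1]$. It is balanced at $x$ if the numbers of incoming and outgoing jumps agree, and we call this number $k_x$.

A \emph{tensor} at $x$ is a real function of the jumps on the edges at $x$ that vanishes on unbalanced configurations. We require it to be invariant under \emph{time reversal}, which reverses the direction of every jump and maps its time $t$ to $1-t$. A choice of tensors is a \emph{network}, with partition function
\[
Z(w)=\sum_N\prod_e\frac{J_e^{N_e}}{N_e!}\int\dd t\prod_xw_x .
\]
Expanding the exponentials in \eqref{cl} shows that the classical theory is the network $w_x=m(k_x)$.

The Dyson series gives $Z_\nu=Z(w^\nu)$ with
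\begin{equation}\label{wnu}
w^\nu=\nu\sum_{j\ge0}e^{-\int_0^1V(u_j(t))\,\dd t}\prod_{\text{jumps}}\big(\text{larger value of }u_j\text{ at the jump}\big)^{1/2}.
\end{equation}
Here $u_j=\nu(j+h)$, and $h$ is the periodic step function with minimum $0$ that goes up by one at incoming jumps and down by one at outgoing jumps. For $x\ne y$, the quantity $Z_\nu\,\nu\Gamma_L(x,y)$ is given by the same sum with one extra incoming jump at $x$ and one extra outgoing jump at $y$, both at time $0$.

Fix $\delta>0$. Let $\mu_*=\mu^{\kappa-\delta/2,g-\delta/2}$, with moments $m_*$, and set
\[
\|w\|=\sup_N\frac{\|w(N,\cdot)\|_{L^2(\dd t)}}{m_*(k)} .
\]
The following estimates are proved in Appendix \ref{app}.

\begin{lemma}\label{tensor}
(i) We have $\|w^\nu-m\|\to0$ as $\nu\to0$. Moreover, $\|w^\nu(N,\cdot)\|_{L^2}\le Ce^{-ck}m_*(k)$ for small $\nu$.

(ii) For $\delta_1>0$ there are $\eta\in(0,\delta_1)$ and sets $\mathcal T_n\subset[0,1]^n$ of measure $(1-\eta)^n$, invariant under $t\mapsto1-t$, with the following property. If $\nu$ is small and the times on each directed edge $e$ at $x$ lie in $\mathcal T_{N_e}$, then
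\[
w^\nu\ge(1-\eta)^{-k}\,m^{\kappa+\delta_1,g+\delta_1}(k).
\]
This remains true with one extra jump at time $0$.
\end{lemma}

\subsection{Networks as mixtures of spin systems}
Let $\mu_R$ be the restriction of $\mu^{\kappa,g}$ to $[0,R]$, with moments $m_R$. Then $\|m-m_R\|\le e^{-\delta R^4/4}$. We call a tensor \emph{admissible} if
\[
\|w-m_R\|\le\varepsilon:=2e^{-\delta R^4/4}.
\]
For fixed $R$, the tensor $w^\nu$ is admissible when $\nu$ is small. We write $\varepsilon'$ for any quantity of the form $C\varepsilon e^{CR^2}$. It tends to zero faster than any power of $R$.

For a polymer $X$, let $E_X$ be the set of edges touching $X$. Let $Z_X(\phi)$ be the integral over the spins in $X$, with respect to $\mu_R$, of $\prod_{e\in E_X}e^{2J_e\re\bar\phi_x\phi_y}$. It is a function of the neighbouring spins. For radii $s$ we put $K_e(s)=2J_es_xs_y$.

\begin{lemma}\label{mixture}
For a network of admissible tensors we have $Z(w)=\E Z_\cX$. Here $Z_\cX$ is the partition function of the ferromagnet with measure $\mu_R$ in which, for each $X\in\cX$, the factor $Z_X$ is replaced by $Z_X+Y_X$. The function $Y_X$ has the form
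\begin{equation}\label{Y}
Y_X=\int\prod_{x\in X}\mu_*(\dd s_x)\,\dd\theta_x\sum_{n\in\Z^{E_X}}c_n(s)\cos(n\cdot\theta),\qquad|c_n(s)|\le\Big(\frac\varepsilon\zeta\Big)^{|X|}\prod_{e\in E_X}I_{n_e}(K_e(s)),
\end{equation}
where $s=r$ outside $X$. It depends only on the tensors in $X$. Vertices with $w_x=m_R$ may be excluded from the polymers.
\end{lemma}

\begin{proof}
Write $w_x=m_R+(w_x-m_R)$ and expand. The vertices carrying the second term split into a compatible family of polymers, and the time integrals factorize over them. Each time variable enters at most two tensors, so Finner's inequality \cite{Fin} gives
\[
\int\dd t\prod_{x\in X}(w_x-m_R)=a(N)\prod_{x\in X}m_*(k_x),\qquad|a(N)|\le\varepsilon^{|X|}.
\]
Write each $m_*(k_x)$ and $m_R(k_x)$ as an integral over a spin, and sum over $N$ with given net current $n$ on $E_X$. This produces $\zeta^{|X|}Y_X$. Only cosines occur, because time reversal shows that $a(N)$ is unchanged when all jumps are reversed. Finally, expand $\prod_{X\in\cX}(Z_X+Y_X)$ and take the expectation using \eqref{shearer}.
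\end{proof}

By Jensen's inequality $Z_X\ge c^{|X|}$. Hence for neighbouring radii in $[-R,R]$,
\begin{equation}\label{Ysmall}
|Y_X|\le(\varepsilon')^{|X|}Z_X,
\end{equation}
and the same bound holds for the first two derivatives of $Y_X$ in a neighbouring radius. For large $R$, each $Z_\cX$ therefore has a positive integrand. Changing one tensor affects at most one polymer of $\cX$, which gives the following.

\begin{corollary}\label{ratio}
For large $R$, networks of admissible tensors have $Z(w)>0$, and changing one tensor multiplies $Z(w)$ by a factor in $[1-\varepsilon',1+\varepsilon']$. In particular, $|\Lambda|^{-1}\log Z_\nu-\pr_L\to0$ as $\nu\to0$, uniformly in $L$.
\end{corollary}

\section{Mean-field limit: proof of Theorem \ref{T1}}\label{s:mf}

For $x=y$ the theorem follows from Corollary \ref{ratio}. Indeed, both pressures are convex in $\kappa$, their derivatives are $-\nu\Gamma_L(0,0)$ and $-\varrho_L$, and $\varrho_L\ge c$. From now on $x\ne y$.

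\subsection{Lower bound}
Let $\mu_1=\mu^{\kappa+\delta/2,g+\delta/2}$ and $\mu_2=\mu^{\kappa+\delta,g+\delta}$. For $D\subset\Lambda$, let $\gamma_D$ be the two-point function at $(x,y)$ of the ferromagnet on $\Lambda\setminus D$ with measure $\mu_1$. It is zero if $x$ or $y$ lies in $D$. We first show that rare vacancies are harmless. For related comparisons in diluted XY models, see \cite{DG,Pei}.

\begin{lemma}\label{vac}
There is $p\in(0,\frac12)$ such that $\E\gamma_D\ge\gamma_L^{\kappa+\delta,g+\delta}(x,y)$ for every random set $D$ with $\P(z\in D\mid D\setminus\{z\})\le2p$ for all $z$.
\end{lemma}

\begin{proof}
We claim that $(\mu_1+q\delta_0)\otimes\mu_2$ is ordered for small $q>0$, where $\delta_0$ is the unit mass at $0$. Only odd $i$ need to be checked. The density $\dd\mu_1/\dd\mu_2$ is strictly increasing. So, comparing $(r,r')$ with $(r',r)$ and keeping only the region $r\ge1$, $r'\le\xi$, the moment is at least
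\[
c_\xi\int_{r\ge1}((1-\xi)r)^{i+j}\,\dd\mu_1-q\int r^{i+j}\,\dd\mu_2 .
\]
Choose $\xi$ with $(1-\xi)^{-4}(g+\delta/2)<g+\delta$. Then this is nonnegative for all $i,j$ if $q$ is small. By Wells' inequality, $\E\gamma_S\ge\gamma_L^{\kappa+\delta,g+\delta}(x,y)$, where $S$ is the set of sites with $r=0$ in the ferromagnet with measure $\mu_1+q\delta_0$.

Next, $\P(z\in S\mid S\setminus\{z\})=q/(q+\av{A_z}_{\Lambda\setminus(S\cup\{z\})})$, where
\[
A_z=\int\mu_1(\dd r_z)\,\dd\theta_z\,\exp\Big(2\re\bar\phi_z\sum_{z'\sim z}\phi_{z'}\Big).
\]
This is a series of monomials with nonnegative coefficients. By \eqref{gin} its expectation is at most $\av{A_z}_{\Lambda\setminus\{z\}}=1/\av{1/A_z}_\Lambda$, which is bounded because the moments are. So for small $p$ there is a coupling with $D\subset S$, and $\gamma_D\ge\gamma_S$.
\end{proof}

Fix $p$ as in the lemma, and fix $R$ so that Corollary \ref{ratio} holds with $\varepsilon'\le\frac14$. For $\delta_1\le\delta/2$ define
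\[
w^0=m^{\kappa+\delta_1,g+\delta_1}(k)\prod_e(1-\eta)^{-N_e/2}\,\mathbf 1\{\text{times on }e\text{ lie in }\mathcal T_{N_e}\},\qquad w^1=w^0+\frac{w^\nu-w^0}p,
\]
where the product is over the directed edges at the vertex. By Lemma \ref{tensor}(ii) we have $0\le w^0\le w^\nu$, so $w^1\ge0$. For bounded $k$, the tensor $w^0$ tends to $m$ in $L^2$ as $\delta_1\to0$, and large $k$ are controlled by Lemma \ref{tensor}(i). Thus $w^0$ and $w^1$ are admissible if we take first $\delta_1$ and then $\nu$ small.

Since $w^\nu=(1-p)w^0+pw^1$, we have
\[
Z_\nu=\sum_Dp^{|D|}(1-p)^{|\Lambda\setminus D|}Z(D),
\]
where $Z(D)$ is the network with $w^1$ on $D$ and $w^0$ elsewhere. The normalized terms define a random set $D$. By Corollary \ref{ratio} it satisfies the hypothesis of Lemma \ref{vac}.

Expand $Z_\nu\,\nu\Gamma_L(x,y)$ in the same way. All terms are nonnegative, so we may discard those in which $x$ or $y$ is in $D$. Fix $D$ and all jumps, with their times, on the edges touching $D$. On every other edge the time integral cancels the factor $(1-\eta)^{-N_e}$. What remains of $Z(D)$ is a nonnegative constant times $\av P$, where $P$ is a monomial and the expectation is in the ferromagnet on $\Lambda\setminus D$ with parameters $(\kappa+\delta_1,g+\delta_1)$. With the two extra jumps we get the same constant times $\av{\bar\phi_x\phi_yP}$.

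Now symmetrize using $\Gamma_L(x,y)=\Gamma_L(y,x)$. By \eqref{gin}, $\av{\re(\bar\phi_x\phi_y)P}\ge\gamma_D\av P$. Hence $\nu\Gamma_L(x,y)\ge\E\gamma_D$, and Lemma \ref{vac} gives the lower bound.

\subsection{Upper bound}
Let $\mu_+=\mu^{\kappa-\delta,g-\delta}$, with moments $m_+$.

\begin{proposition}\label{upper}
Let $R$ be large. Consider a network of admissible tensors and two vertices $a,b$ with tensor $m_R$. Then the expectation of $\re\bar\phi_a\phi_b$ in the network is at most its expectation in the ferromagnet with measure $\mu_+$ on the same graph.
\end{proposition}

By Lemma \ref{mixture} it suffices to prove this for each $Z_\cX$, with polymers avoiding $a$ and $b$. Fix $\cX$, and let $\Lambda_0$ be the set of vertices outside its polymers. Let $\av\cdot_r$ be the $\mu_+$-ferromagnet conditioned on the radii $r$ in $\Lambda_0$. Let $\av\cdot'_{r'}$ be the corresponding conditional expectation for $Z_\cX$. In the term $Y_X$, observables are evaluated with radius $0$ on $X$.

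\begin{lemma}\label{cond}
Suppose that $r\ge r'$ and $r'\le R$ on $\Lambda_0$. Let $x\in\Lambda_0$, and let $y$ be in $\Lambda_0$ or adjacent to $x$. Then $\av{r_y\cos(\theta_x-\theta_y)}_r\ge\av{r_y\cos(\theta_x-\theta_y)}'_{r'}$.
\end{lemma}

\begin{proof}
Up to normalization, the difference is the integral over $\alpha,\beta$ of the two-replica weight times
\[
O=r_y\cos(\alpha-\beta)_{xy}-r_y'\cos(\alpha+\beta)_{xy}.
\]
By \eqref{cs}, the factors of edges within $\Lambda_0$ are positive semidefinite, and so is $O$ if $y\in\Lambda_0$. It remains to treat the factor of each polymer $X$. We include $O$ in this factor if $y\in X$, and otherwise set $O=1$ below. Let $O_0$ be $O$ at $r_y'=0$, and put
\[
\Psi(r)=W_{K(r)}(\alpha-\beta)\,O_0,\qquad\mathcal A=\int\prod_{z\in X}\mu_+(\dd r_z)\,\Psi(r),
\]
where the edges range over $E_X$. The kernel $\Psi(r)$ is positive semidefinite and increases with $r$. The factor of $X$ is $\mathcal A_1+\mathcal A_2$, where $\mathcal A_1$ comes from $Z_X$ and $\mathcal A_2$ from $Y_X$. We shall show that
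\begin{equation}\label{A12}
\mathcal A_1\succeq(c/R^2)^{|X|}\mathcal A,\qquad\pm\mathcal A_2\preceq(\varepsilon')^{|X|}\mathcal A,
\end{equation}
which proves the lemma for large $R$.

We have
\[
\mathcal A_1=\int\prod_{z\in X}\mu_+(\dd r_z)\mu_R(\dd r_z')\,W_{K(r)}(\alpha-\beta)\,W_{K(r')}(\alpha+\beta)\,O .
\]
Since $r\ge r'$ outside $X$, the integrand is a series in the variables $r_z\pm r_z'$, $z\in X$, with positive semidefinite coefficients. Let $\pi$ be $1-e^{-\delta}$ times the restriction of $\mu_+\otimes\mu_R$ to $\{r\ge1,\ r'\le1/(16R)\}$. The density $\dd\mu_R/\dd\mu_+=e^{-\delta r^2-\delta r^4/2}\mathbf 1_{r\le R}$ is decreasing, and it drops by at least a factor $e^{-\delta}$ between $r'$ and $r$ on this set. So $\mu_+\otimes\mu_R-\pi$ dominates its mirror image on $\{r>r'\}$, and is therefore ordered.

We may thus replace $\mu_+\otimes\mu_R$ by $\pi$ at each $z\in X$ for a lower bound. On the support of $\pi$, Lemma \ref{bessel}(ii) applies to every edge of $E_X$, and $O\succeq O_0/2$ by \eqref{cs}. We have $\mu_R([0,1/(16R)])\ge c/R^2$. Since $\Psi$ is increasing, removing the restriction $r\ge1$ costs only a constant per site. This proves the first bound in \eqref{A12}.

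For $\mathcal A_2$ we insert \eqref{Y}, in which $s=r'$ outside $X$. Choose $\xi>1$ with $\xi^{-4}(g-\delta/2)>g-\delta$. Let $\tilde s=\xi s$ on $X$ and $\tilde s=s$ outside. Then $I_n(K_e(s))\le\xi^{-|n|}I_n(K_e(\tilde s))$ for all $e\in E_X$. Write $W_{K(r)}=W_{K(r\wedge\tilde s)}W_{K(r)-K(r\wedge\tilde s)}$, and apply Lemma \ref{bessel}(i) to the first factor with $K=K(\tilde s)$. Since $K(\tilde s)+K(r)-K(r\wedge\tilde s)\le K(r\vee\tilde s)$, summing over $n$ gives
\[
\pm\Psi(r)\sum_nc_n(s)\cos(n\cdot(\alpha+\beta))\preceq(C\varepsilon)^{|X|}\,\Psi(r\vee\tilde s)\prod_{e\in E_X}I_0(K_e(\tilde s)).
\]
The last product is at most $\prod_{z\in X}e^{Cs_z^2+CR^2}$, and $r\vee\tilde s=r$ outside $X$. By the choice of $\xi$, the image of $e^{Cs^2}\mu_*(\dd s)$ under $s\mapsto\xi s$ is at most $C\mu_+$. The image of $\mu_+\otimes\mu_+$ under the maximum is also at most $C\mu_+$. Integrating over $r$ and $s$ proves the second bound.
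\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $z(r)$ and $z'(r')$ be the partition functions at fixed radii in $\Lambda_0$. Then
\[
\partial_x\log z=\sum_{y\sim x}2J_{xy}\av{r_y\cos(\theta_x-\theta_y)}_r .
\]
The same formula holds for $z'$ with an additional term $A(r_x')/z'(r')$, in which the derivative falls on one of the factors $Y_X$ adjacent to $x$. The substitution $\theta_x\mapsto\theta_x+\pi$ shows that $A$ is odd on $[-R,R]$. As $r_x'$ varies in this interval, the weight changes by a factor of at most $e^{CR^2}$, and its logarithmic derivative is at most $CR$. Hence \eqref{Ysmall} gives $|A'|\le\varepsilon'z'(r')$, and so $|A(r_x')|\le\varepsilon'r_x'z'(r')$.

On the other hand, $\partial_r\log(\dd\mu_+/\dd\mu_R)\ge2\delta r$ on $(0,R)$. For large $R$, Lemma \ref{cond} therefore verifies Holley's criterion, and the radii on $\Lambda_0$ can be coupled with $r\ge r'$. Applying Lemma \ref{cond} to the pair $a,b$ under this coupling finishes the proof.
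\end{proof}

To obtain the upper bound in Theorem \ref{T1}, attach new vertices $a$ to $x$ and $b$ to $y$ by edges of coupling $J$, and give them the tensor $m_R$. At $x$ and $y$ use the following tensor. It is $w^\nu$ if the new edge has no jump. It is $w^\nu$ with that jump moved to time $0$ if there is exactly one. Otherwise it is $m(k)$. Since $w^\nu$ is invariant under a common shift of all times modulo $1$, this tensor is admissible for small $\nu$. At order $J^2$, Proposition \ref{upper} reads
\[
\Big(\frac{m_R(1)}{m_R(0)}\Big)^2\nu\Gamma_L(x,y)\le\Big(\frac{m_+(1)}{m_+(0)}\Big)^2\gamma_L^{\kappa-\delta,g-\delta}(x,y).
\]
The ratio of the prefactors tends to $1$ as $\delta\to0$ and $R\to\infty$. Using this bound with a smaller $\delta$, together with \eqref{gin}, completes the proof of Theorem \ref{T1}.\qed

\section{Classical field theory: continuity of the density}\label{s:jump}

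From now on $d\ge3$.

\begin{proposition}\label{nojump}
Given $q>0$ and a compact set of parameters, there is $\delta>0$ with the following property. If $M_L(\kappa,g)\to0$ along a sequence of $L$, then $\varrho_L(\kappa-\delta,g)-\varrho_L(\kappa,g)\le q$ for all large $L$ in the sequence.
\end{proposition}

\begin{corollary}\label{diff}
The function $\pr(\cdot,g)$ is differentiable at every $\kappa\ge\kappa_c(g+)$.
\end{corollary}

\begin{proof}
Apply the proposition at $(\kappa+\delta/2,g')$ with $g'>g$. By convexity, the slopes of the secants of $\pr(\cdot,g')$ over $[\kappa-\delta/2,\kappa]$ and $[\kappa,\kappa+\delta/2]$ differ by at most $q$. Let $g'\to g$, and then $q\to0$.
\end{proof}

In this section constants do not depend on $\delta$, and $n=|\Lambda|$.

\subsection{Cycle representation of two replicas}
For the XY model, a representation of this kind was introduced by van Engelenburg and Lis \cite{vEL}. We extend it to $|\phi|^4$ using the Lee--Yang theorem.

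Add to each vertex a \emph{marked} loop with coupling $1$, and compensate by adding $2u$ to $V(u)$. Let $m(k)$ denote the moments for this modified $V$. Add also a \emph{special} loop with coupling $\delta/2$, which turns $\kappa$ into $\kappa-\delta$.

Expand two independent replicas, called red and blue. A term consists of $N_e$ labelled \emph{legs} on each undirected edge or loop. Each leg has a colour and an orientation $\sigma$, and each colour is balanced at each vertex. The weight is $\prod_eJ_e^{N_e}/N_e!\,\prod_xm(a_x)m(b_x)$, where $a_x$ and $b_x$ count the incoming red and blue legs. Put $k_x=a_x+b_x$. Let $\tau=\sigma$ on red legs and $\tau=-\sigma$ on blue legs. Then $(\sigma,\tau)$ ranges over all pairs of balanced orientations.

By the Lee--Yang theorem for the two-component $|\phi|^4$ measure \cite{DN}, the entire function $\sum_km(k)z^k/k!^2$ has only negative zeros. It has order $2/3$ and is not a polynomial. So $m(k)=m(0)\,k!^2e_k(t)$, where $e_k$ is the elementary symmetric function of an infinite sequence of numbers $t_i>0$.

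Let $S_{k,j}(t)$ be the monomial symmetric function of degree $k$ with $j$ exponents equal to $2$ and the others equal to $1$. With $k=a+b$ we have $e_ae_b=\sum_j\binom{k-2j}{a-j}S_{k,j}$. Therefore
\begin{equation}\label{ckj}
m(a)m(b)=\sum_ja!\,b!\binom aj\binom bj\,c(k,j),\qquad c(k,j)=m(0)^2j!^2(k-2j)!\,S_{k,j}(t).
\end{equation}
For $0\le2j\le k$, the numbers $c(k,j)$ are positive and continuous in $(\kappa,g)$.

The coefficient of $c(k,j)$ in \eqref{ckj} counts the pairings of $\sigma$-incoming with $\sigma$-outgoing half-legs in which exactly $j$ red incoming half-legs are paired with blue ones. These $j$ pairs are exactly those in which both half-legs are $\tau$-incoming. Thus $j$ does not depend on $\sigma$.

We obtain a probability measure $\P$ on $(N,\tau,\pi,\sigma)$ with weight $\prod_eJ_e^{N_e}/N_e!\,\prod_xc(k_x,j_x)$. Here $\pi$ pairs the half-legs at each vertex, and so decomposes the legs into cycles, and $\sigma$ is an orientation of each cycle. Summing over $\sigma$ gives a factor $2$ per cycle.

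Let $\P'$ be $\P$ conditioned on all special legs being red. Under $\P'$ the replicas have parameters $\kappa-\delta$ and $\kappa$. The conditioning event has probability equal to the ratio of their partition functions, so
\begin{equation}\label{PP}
\P\ge e^{-C\delta n}\,\P'.
\end{equation}
Under $\P'$ the $k_x$ have bounded second moments, and the mean number of special legs is at most $C\delta n$.

Call $x\ne y$ \emph{linked} if they are joined by a stretch of a cycle without special legs. We claim that
\begin{equation}\label{link}
\P'(x,y\text{ linked},\ k_x,k_y\le k_0)\le C_{k_0}\gamma_L^{\kappa,g}(x,y).
\end{equation}
To see this, cut the cycle at both ends of such a stretch. Add two legs with opposite $\tau$ on an auxiliary edge $xy$, the first closing up the stretch and the second closing up the rest. The first new cycle has no special leg, so we may orient it in such a way that the two new legs have different colours. This map is injective and changes the weight by a bounded factor. The configurations with one red and one blue auxiliary leg have total relative weight $8\gamma_L^{\kappa-\delta,g}(x,y)\gamma_L^{\kappa,g}(x,y)$, which proves \eqref{link}.

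\subsection{Proof of Proposition \ref{nojump}}
Suppose that the difference of the densities exceeds $q$ for arbitrarily large $L$ in the sequence. We shall choose constants $k_0,c_0,b,k_1,k_2,K,\delta$ in this order.

\emph{Step 1. Ladder legs.}
When a cycle is traversed, give a marked leg the score $+1$ if it is traversed along $\tau$ and $-1$ otherwise. Give all other legs the score $0$. The \emph{arm} of a marked leg consists of the $K$ legs met by starting with that leg and following its cycle in its $\tau$-direction. We call the marked leg a \emph{ladder leg} if the legs of its arm are distinct and not special, and all partial sums of their scores are positive. This notion does not depend on $\sigma$.

Traverse all cycles along $\sigma$. The total score is the number of red marked legs minus the number of blue ones, so its $\P'$-mean is at least $2qn$. Cycles without special legs contribute zero to the mean, because their orientation is uniform. Cut the other cycles into arcs at the special legs. Consider an arc of total score $s>0$. For each $i=0,\dots,s-1$, the leg following the last visit of the partial sum to $i$ is a ladder leg, unless it is among the last $K$ legs of the arc. So the mean number of ladder legs is at least $(2q-CK\delta)n$, which is at least $qn$ for $\delta\le cq/K$.

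\emph{Step 2. Unlinked pairs.}
Call $x$ \emph{good} if it carries a ladder leg and $k_x\le k_0$. There are at most $k_x$ ladder legs at $x$. By translation invariance and the moment bound, $\P'(x\text{ good})\ge c_0$, where $k_0$ and $c_0>0$ do not depend on $K$ or $\delta$.

Let $B$ be a cube of side $b$. By Cauchy--Schwarz, the average over $x,y\in B$ of the probability that both are good is at least $c_0^2$. By \eqref{link} and \eqref{box}, for large $b$ and $L$ there are $x\ne y$ in $B$ that are both good and not linked, with probability at least $c_0^2/2$. For large $k_1$, with probability at least $c_0^2/4$ we have in addition $k_z\le k_1$ for all $z\in B$.

Call a translate of $(B,x,y)$ \emph{open} if all of this holds for it. Put $c_1=c_0^2/16$. Let $\mathcal B$ be the event that at least $2c_1n$ translates are open and that there are at most $k_2n$ legs in total. For large $k_2$ we have $\P'(\mathcal B)\ge c_1$, so \eqref{PP} gives
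\begin{equation}\label{Blow}
\P(\mathcal B)\ge c_1e^{-C\delta n}.
\end{equation}

\emph{Step 3. Kinks are rare.}
A \emph{kink} is a pair of ladder legs whose tails are joined by a stretch of unmarked legs of their cycle. Their arms then point away from each other. Between consecutive kinks on a cycle lies a stretch that begins with a ladder leg pointing forward and ends with one pointing backward. If it had at most $K$ legs, its score would be positive in both directions, which is impossible. So the number of kinks is at most the number of legs divided by $K$.

\emph{Step 4. Creating kinks.}
We work with the marginal of $\P$ on $(N,\tau,\pi)$. Let $K\ge b$ and $\ell=\lfloor c_1n/(CK)^d\rfloor$, with $C$ large. On $\mathcal B$ there are at least $(c_1n)^\ell/\ell!$ sets of $\ell$ open translates at mutual distance more than $4K$.

In each chosen translate, pick ladder legs at $x$ and $y$ by a fixed rule, and undo the pairing at their tails. Along a fixed path in $B$ from $x$ to $y$, add two strands of new legs with opposite $\tau$. Give the new legs the last labels on their edges. Use one strand to join the two tails, and the other to join their former partners. The two arms are unchanged, because their legs are distinct, $x$ and $y$ are not linked, and the other translates are far away. So we have created a kink.

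Each such operation changes the number of cycles by at most one. It therefore multiplies the weight by at least a constant $c_2>0$, which depends on $b$ and $k_1$ but not on $K$ or $\delta$. The resulting configuration has at most $2k_2n$ legs. Together with its set of $\ell$ new kinks, it determines the original configuration and the chosen translates. By Step 3,
\[
\P(\mathcal B)\,\frac{(c_1n)^\ell}{\ell!}\,c_2^\ell\le\frac{(2k_2n/K)^\ell}{\ell!}.
\]
For large $K$ this gives $\P(\mathcal B)\le2^{-\ell}$. If $\delta$ is small, depending on $K$, this contradicts \eqref{Blow} for large $n$.\qed

\section{Classical field theory: proof of Theorem \ref{T3}}\label{s:crit}

\subsection{The free state}
Let $\av\cdot$ be the limit of the ferromagnets \eqref{cl} on boxes increasing to $\Z^d$, with the outgoing edges deleted. It exists by \eqref{gin}, is invariant under the lattice symmetries, and satisfies \eqref{SD}. It is reflection positive for reflections through sites and through bonds \cite{FILS}. Put $G(x)=\av{\phi_x\bar\phi_0}$ and $\chi=\sum_xG(x)$.

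\begin{lemma}\label{free}
If $\kappa<\kappa_c$, then $\chi=\infty$. If $\kappa>\kappa_c$, then $M_L\to0$, $G(0)=\varrho(\kappa,g)$, and
\begin{equation}\label{IR}
0\le\hat G\le1/\cE,\qquad G(x)\le C(1+|x|)^{2-d},
\end{equation}
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\pr$ be differentiable at $\kappa$, and let $\tilde G$ be a limit point of $\gamma_L(\cdot,0)$. Then $\tilde G\ge G$, and $\tilde G(0)=G(0)=\varrho$ by convexity. Couple the radii $r$ on the torus with the radii $r'$ on the box obtained by cutting it open, so that $r\ge r'$. Let $\Phi\ge\Phi'$ be the conditional expectations of $\re\phi_x\bar\phi_0$ given the radii.

If $\tilde G(x)=G(x)$, then $\Phi-\Phi'$ and $r_x^2-r_x'^2$ are nonnegative and their means tend to zero. By the moment bounds, $\E[r_x^2\Phi-r_x'^2\Phi']\to0$. Now \eqref{SD} with $O=\bar\phi_0$ gives $\Delta(\tilde G-G)(x)=0$, so $\tilde G=G$ at the neighbours of $x$. By induction $\tilde G=G$ everywhere.

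The points of differentiability are dense, so \eqref{box} and monotonicity give $\chi=\infty$ for $\kappa<\kappa_c$. Let $\kappa>\kappa_c$. This is a point of differentiability by Corollary \ref{diff}, and $M_L\to0$ along a subsequence. Along it the infrared bound passes to the limit without an atom at $k=0$. Then \eqref{box} gives $M_L\to0$ along the full sequence. The pointwise bound follows from \eqref{box} and the Messager--Miracle-Sol\'e inequality, which states that $G(x)\le G(y)$ for $|y|_1\le|x|_\infty$. That inequality holds for plane rotators \cite{MM,vEL}, and passes to $|\phi|^4$ by the approximation of \cite{DN}.
\end{proof}

For $\kappa>\kappa_c$ define
\[
E=(-\Delta)^{-1}(\cdot,0)-G,\qquad\sigma=E(0)=\varrho_0-\varrho,\qquad b=\kappa+2g\varrho,\qquad\Xi(x)=\av{F_x\bar F_0}.
\]
Since $\hat E\ge0$, we have $|E|\le\sigma$. Equation \eqref{SD} with $O=\bar\phi_0$ and $O=\bar F_0$ gives
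\begin{equation}\label{FE}
\av{F_x\bar\phi_0}=-\Delta E(x),\qquad\Xi(x)=b\,\delta_{x0}-\Delta^2E(x).
\end{equation}
By Corollary \ref{diff}, $\sigma$ decreases to $\varrho_0-\varrho_c$ as $\kappa\downarrow\kappa_c$.

\subsection{Strict inequality}
Let $e$ be a neighbour of $0$. Take a box symmetric about the midplane of the bond $0e$, and let $\Theta$ be the antilinear reflection. Let $\av\cdot'$ be the ferromagnet with this bond deleted, which is still reflection positive. Put $O_{ij}=F_0\phi_0^i\bar\phi_0^j$. Expanding the factor of the bond gives
\[
\av{F_0\bar F_e}=\av{e^{-2\re\bar\phi_0\phi_e}}\sum_{i,j}\frac{\av{O_{ij}\,\Theta O_{ij}}'}{i!\,j!}\ge c\,\big(|\av{O_{01}}'|^2+|\av{O_{12}}'|^2\big).
\]
Here we used Jensen's inequality for the prefactor and the Cauchy--Schwarz inequality of reflection positivity for the sum. Now $\kappa O_{01}+gO_{12}=|F_0|^2$. Moreover $\av{|F_0|^2}'\ge c$, because the moment bounds imply that $\phi_0$ has a density bounded below on the unit disc. So $\Xi(e)\ge c$. By \eqref{FE}, $\Xi(e)\le(4d)^2\sigma$. This proves the first claim of Theorem \ref{T3}.

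In the rest of this section $d=3$, and constants are universal.

\subsection{Skeleton inequalities}
Let $U_4(x,y,z,w)$ be the connected part of $\av{\phi_x\bar\phi_y\phi_z\bar\phi_w}$, and write $G_{xy}=G(x-y)$. Put
\[
T_u=G_{xu}G_{yu}G_{zu}G_{wu},\qquad S_u=\sum_v\sum G_{\cdot u}G_{\cdot u}\,G_{uv}^2\,G_{\cdot v}G_{\cdot v}.
\]
The inner sum is over the six ways of attaching two of $x,y,z,w$ to $u$ and the other two to $v$. The next lemma is due to Brydges, Fr\"ohlich and Sokal \cite{BFS}, except for the restriction to a set $Q$. We need this restriction because $\sum_uS_u$ may diverge at $\kappa_c$.

\begin{lemma}\label{skel}
For every $Q\subset\Z^3$ we have $2g\sum_{u\in Q}(T_u-CgS_u)\le-U_4\le2g\sum_uT_u$.
\end{lemma}

\begin{proof}
It suffices to work in a box. Let $G^t$ be the two-point function with $\kappa$ replaced by $\kappa+t_u$ at each site $u$. For $t\ge0$ we have $G^t\le G$. The random walk representation \cite{BFSp,BFS} provides positive measures $P_{xy}$ on local times $l\ge0$, of total mass $G_{xy}$, with the following two properties. First,
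\[
\av{\phi_x\bar\phi_y\phi_z\bar\phi_w}=\int P_{xy}(\dd l)\,G^{gl}_{zw}+\int P_{xw}(\dd l)\,G^{gl}_{zy}.
\]
Second, splitting the walk at $u$ gives $\int P_{xy}(\dd l)\,l_uf(l)=\int P_{xu}(\dd l)\,P^{gl}_{uy}(\dd l')\,f(l+l')$, where $P^t$ is the measure for $G^t$. Thus $-U_4=I(x,y;z,w)+I(x,w;z,y)$, with
\[
I(x,y;z,w)=\int P_{xy}(\dd l)\,(G-G^{gl})_{zw}\ge0.
\]
Moreover,
\begin{gather*}
\int P_{xy}\,l_u=G_{xu}G_{uy}-I(x,u;u,y),\qquad\int P_{xy}\,l_ul_v\le G_{uv}(G_{xu}G_{vy}+G_{xv}G_{uy}),\\
-\partial_{t_u}G^t_{zw}=G^t_{zu}G^t_{uw}+U_4^t(z,w,u,u).
\end{gather*}
Since $U_4^t\le0$, we get $(G-G^t)_{zw}\le\sum_ut_uG_{zu}G_{uw}$. Hence $I\le g\sum_uT_u$, which is the upper bound.

Inserting these bounds, we find for $0\le t\le gl$ that
\[
-\partial_{t_u}G^t_{zw}\ge G_{zu}G_{uw}-g\sum_vl_vG_{uv}(G_{zv}G_{uw}+G_{zu}G_{vw})-2g\sum_vG_{zv}G_{vu}^2G_{vw}.
\]
Use $G^{gl}\le G^{gl\mathbf 1_Q}$ and integrate along the segment from $t=0$ to $t=gl\mathbf 1_Q$. Then integrate against $P_{xy}$. The main term is $g\sum_{u\in Q}T_u$, and every other term is bounded by $Cg^2\sum_{u\in Q}S_u$.
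\end{proof}

The same representation gives the Gaussian inequality $\av{|X|^{2j}}\le j!\,\av{|X|^2}^j$ for $X=\sum_xh(x)\phi_x$ with $h\ge0$. It also gives $-\partial_\kappa G\le G*G$ in a box. Applied to the maximal row sum of $G$, this shows that $1/\chi$ is Lipschitz in $\kappa$.

\subsection{Upper bound on the shift}
This argument follows \cite{BFS}. By Lemma \ref{free} and the continuity of $1/\chi$, we can choose $\kappa>\kappa_c$ with $\chi=g^{-2}$. Splitting at $|x|=1/g$ and using \eqref{IR} gives $\sum_xG(x)/(1+|x|)\le C/g$. Since also $G^2*G^2\le C/(1+|x|)$, we get
\[
\sum_x|x|\,G(x)^3\le C/g,\qquad\|G\cdot(G^2*G^2)\|_1\le C/g .
\]
By \eqref{SD} and Lemma \ref{skel} with $Q=\Z^3$,
\[
(-\Delta+b)G=\delta_0+2g^2G^3*G-\mathcal R,\qquad0\le\mathcal R\le Cg^3\big(G\cdot(G^2*G^2)\big)*G .
\]
Let $\Pi$ be the Fourier transform of $2g^2G^3$. Then $(\cE+b-\Pi)\hat G=1-\hat{\mathcal R}$. At $k=0$ this gives $b-\Pi(0)\le g^2$. Therefore
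\[
(\cE+g^2)\,\hat G\ge1-\hat{\mathcal R}-(\Pi(0)-\Pi)/\cE .
\]
Divide by $\cE+g^2$ and integrate. The first term on the right gives at least $\varrho_0-Cg$. The second contributes at most $Cg^2\int\dd k\,\cE^{-1}(\cE+g^2)^{-1}\le Cg$ in absolute value. The third contributes at most $Cg^2\sum_x|x|G(x)^3\le Cg$, because $\int\dd k\,(1-\cos k\cdot x)/\cE^2\le C|x|$. Hence $\varrho_c\ge\varrho\ge\varrho_0-Cg$.

\subsection{Lower bound on the shift}
By the strict inequality we may take $g$ small. Let $\kappa>\kappa_c$ and assume that $\sigma\le g$. We show that $\sigma\ge cg$.

Let $\ell=\lfloor s/g\rfloor$, where $s$ is a small constant. Let $h$ be the uniform probability distribution on $\{0\}\times[1,\ell]^2$. Put $X=\sum_xh(x)\phi_x$, so that $\av{|X|^2}\le C/\ell$.

\emph{Step 1. $X$ is not Gaussian.}
Let $\psi=G*h$ and $Q=[1,\ell]^3$. By \eqref{IR}, $\psi(v)\le C/(\ell+|v|)$. On $Q$ we have $\psi\ge c/\ell-\sigma\ge c'/\ell$. Hence $\sum_vG_{uv}^2\psi(v)^2\le C/\ell$ for $u\in Q$. For small $s$, Lemma \ref{skel} gives
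\begin{equation}\label{nonG}
2\av{|X|^2}^2-\av{|X|^4}\ge2g\sum_{u\in Q}\psi(u)^2\big(\psi(u)^2-Cg/\ell\big)\ge cs/\ell^2 .
\end{equation}

\emph{Step 2. Consequences of small $\sigma$.}
The first identity in \eqref{FE} gives $|\kappa\varrho+g\av{|\phi_0|^4}|\le C\sigma$. With the Gaussian inequality this implies $|\kappa|\le Cg$ and $\Xi(0)\le Cg^2$. The second identity then gives
\begin{equation}\label{bb}
0\le\hat\Xi=b-\cE^2\hat E\le b\le C(\sigma+g^2).
\end{equation}
Reflection positivity through sites and bonds implies the following \cite{FILS}. After testing against any function of the transverse variables, $\Xi$ has the form $\int_0^1t^{|x_j|}\,\dd\nu(t)$ with $\nu\ge0$. So $\hat\Xi$ decreases in each $|k_j|$, and $\cE^2\hat E$ increases in each $|k_j|$.

Write $k=(k_1,q)$. For $|q|_\infty\le1$, the integral of $\cE(k_1,q')^{-2}$ over the set $\{q':|q_j'|\ge|q_j|\text{ for both }j\}$ is at least $c/\cE(k_1,q)$. Since $\int\hat E=\sigma$, monotonicity gives
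\begin{equation}\label{line}
\int\dd k_1\,(\cE\hat E)(k_1,q)\le C\sigma\qquad\text{for almost all }|q|_\infty\le1 .
\end{equation}

\emph{Step 3. Approximate Gaussian integration by parts.}
Define $\omega(q)\ge0$ by $\cE(k)=2\cosh\omega-2\cos k_1$. For a function $f$ on $\Z^2$ write $\phi_j(f)=\sum_zf(z)\phi_{(j,z)}$. By \eqref{IR}, the spectral density of $\phi_0(\cdot)$ is at most $1/(2\sinh\omega)\le C/|q|$.

For $\xi\in(0,1)$, let $h'$ be the Fourier restriction of $h$ to $\{\xi/\ell\le|q|_\infty\le1\}$. Define $f,f'$ by $\hat f=\hat h'/(2\sinh\omega)$ and $\hat f'=e^{-\omega}\hat f$. Since $\|h\|_2=1/\ell$, we have
\[
\av{|\phi_0(h-h')|^2}\le C(\xi/\ell+\ell^{-2}),\qquad\|f\|_2^2\le C/\xi^2 .
\]
With $Y_\pm=\phi_0(f')-\phi_{\pm1}(f)$ we have $\sum_zf(z)(-\Delta\phi)_{(0,z)}=\phi_0(h')+Y_++Y_-$. Moreover,
\[
\av{Y_+\bar Y_-}=\int\dd k\,|\hat f(q)|^2(e^{-\omega}-e^{ik_1})^2\,\hat G(k).
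\]
If $\hat G$ is replaced by $1/\cE=e^{-\omega}|e^{-\omega}-e^{ik_1}|^{-2}$, then the $k_1$-integral vanishes by Cauchy's theorem. Hence \eqref{line} gives $|\av{Y_+\bar Y_-}|\le C\sigma\|f\|_2^2$.

Let $O$ be a polynomial in $X$ and $\bar X$. Reflection positivity in the plane $x_1=0$ gives $|\av{Y_\pm O}|^2\le\av{Y_+\bar Y_-}\av{|O|^2}$. By \eqref{bb}, the variance of $\sum_zf(z)F_{(0,z)}$ is at most $b\|f\|_2^2$. Summing \eqref{SD} against $f$ therefore yields
\[
\big|\av{XO}-(f,h)\av{\partial O/\partial\bar X}\big|\le\mathfrak e\,\av{|O|^2}^{1/2},\qquad\mathfrak e^2=C\Big(\frac\xi\ell+\frac1{\ell^2}+\frac{\sigma+g^2}{\xi^2}\Big).
\]
Take $O=\bar X$ and $O=\bar X^2X$, and use the Gaussian inequality. This bounds the left side of \eqref{nonG} by $C\mathfrak e\,\ell^{-3/2}$. So $\mathfrak e^2\ge cs^2/\ell$. Choosing $\xi$ to be a small multiple of $s^2$, we get $\sigma+g^2\ge c(s)\,g$ for small $g$. Hence $\sigma\ge c'g$, and the proof of Theorem \ref{T3} is complete.\qed

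\section{Proofs of Theorems \ref{T2} and \ref{T4}}\label{s:end}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\kappa_\pm=\kappa_c(g\pm)$, so that $\kappa_+\le\kappa_-$. These numbers agree outside a countable set of $g$. By Corollary \ref{diff}, $\pr(\cdot,g)$ is differentiable at both. Derivatives of convex functions converge at points of differentiability of the limit. So $\varrho_c(g\pm)$ exist and equal $\varrho(\kappa_\pm,g)$.

Let $\varrho>\varrho_c(g+)$. Choose points of differentiability $\kappa_2<\kappa_1<\kappa_+$ with $\varrho(\kappa_1,g)<\varrho<\varrho(\kappa_2,g)$. By Corollary \ref{ratio} and convexity, under the smallness assumptions of the theorem the value $\kappa_L$ that gives density $\rho$ lies in $[\kappa_2,\kappa_1]$ for all large $L$. Choose $\delta$ with $\kappa_1+\delta<\kappa_c(g+2\delta)$. By Theorem \ref{T1} and \eqref{gin}, the condensate density is at least $\nu^{-1}(1-\delta)M_L(\kappa_1+\delta,g+2\delta)$. This has a positive limit inferior.

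If $\varrho<\varrho_c(g-)$, the same argument confines $\kappa_L$ to a compact interval $[\kappa_1,\kappa_2]$ with $\kappa_1>\kappa_-$. Choose $\delta$ with $\kappa_1-\delta>\kappa_c(g-2\delta)$. The condensate density is then at most $\nu^{-1}(1+\delta)M_L(\kappa_1-\delta,g-2\delta)$, which tends to zero by Lemma \ref{free}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By dominated convergence, $\rho/T_c^0(\rho)\to\varrho_0$ as $\rho\to\infty$. Therefore $\nu\to0$, $\nu\rho\to\varrho_0/\vartheta$ and $UT\to g=\lambda\vartheta/\varrho_0$, uniformly for $\vartheta$ in compact sets. By Theorem \ref{T2} and compactness, it suffices to compare $\varrho_0/\vartheta$ with $\varrho_c(g\pm)$.

For $\vartheta\le1$ we have $\varrho_0/\vartheta\ge\varrho_0>\varrho_c(g+)$ by Theorem \ref{T3}. For $\vartheta\in[1,2]$ the same theorem gives $\varrho_c(g+)\le\varrho_0-c_\lambda$ with $c_\lambda>0$. Since $\varrho_0/\vartheta\ge\varrho_0-\varrho_0(\vartheta-1)$, we may take $\vartheta_\lambda=1+c_\lambda/(2\varrho_0)$. This proves (i).

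For $d=3$ and small $\lambda$ we can take $c_\lambda=c\lambda$, and $\varrho_c(g-)\ge\varrho_0-C\lambda$ for $\vartheta\le2$. Since $\varrho_0/\vartheta\le\varrho_0-\varrho_0(\vartheta-1)/2$ on $[1,2]$, claim (ii) follows.
\end{proof}

\appendix
\section{Proof of Lemma \ref{tensor}}\label{app}

(i) For fixed $k$ we have $0\le h\le k$, so \eqref{wnu} converges to $m(k)$ as a Riemann sum, uniformly in the times. It remains to prove the bound for large $k$.

Let $a>0$ be small, and divide $[0,1]$ into $M=\lceil ak\rceil$ equal intervals. Let $k_i$ be the number of jumps in the $i$-th interval, so that $\sum_ik_i=2k$. Let $v_i$ be the maximum of $u_j$ there. On this interval $u_j\ge v_i-\nu k_i$, and hence $u_j^2\ge(1-a)v_i^2-\nu^2k_i^2/a$. Also $V(u)\ge(g-a)u^2/2+u-C_a$ and $u_j\ge\nu j$. With $g_1=(g-a)(1-a)$, this gives
\[
w^\nu\le C_ae^{2g\nu^2k/a^2}\prod_i\sup_vv^{k_i/2}e^{-g_1v^2/2M}=C_ae^{2g\nu^2k/a^2}\prod_i\Big(\frac{k_iM}{2g_1e}\Big)^{k_i/4}.
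\]
The $k_i$ are multinomial, and $(k_i/e)^{k_i}\le k_i!$. Therefore
\[
\int\dd t\,(w^\nu)^4\le C_ae^{8g\nu^2k/a^2}(2g_1)^{-2k}(2k)!\binom{2k+M}M .
\]
Taking first $a$ and then $\nu$ small gives $\|w^\nu\|_{L^2}\le C(k/g'e)^{k/2}$ for any fixed $g'<g$. By Laplace's method, $m_*(k)\ge c(k/g''e)^{k/2}$ for any fixed $g''>g-\delta/2$. Choosing $g''<g'$ proves the claim.

(ii) The substitution $u\mapsto\xi u$ shows that $m^{\kappa,g+\delta_1/2}(k)\ge\xi^{k+1}m^{\kappa+\delta_1,g+\delta_1}(k)$ for some $\xi>1$. Choose $\eta<\delta_1$ with $(1-\eta)\xi>1$.

For $n\ge1$, the discrepancy $\sup_t|\#\{i:t_i\le t\}-nt|$ has no atoms and is invariant under $t\mapsto1-t$. Let $\mathcal T_n$ be its sublevel set of measure $(1-\eta)^n$. By the Dvoretzky--Kiefer--Wolfowitz inequality, the discrepancy is at most $C_\eta\sqrt n$ on $\mathcal T_n$. So under the hypothesis of the lemma $h\le C_\eta\sqrt{k+1}$, with or without an extra jump.

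Consequently, for $u\in[\nu j,\nu(j+1)]$ and all $t$,
\[
V(u_j(t))\le V(u)+\delta_1u^2/4+C_{\eta,\delta_1}\nu(k+1).
\]
The product in \eqref{wnu} is at least $(\nu(j+1))^k\ge u^k$. Hence $w^\nu\ge e^{-C_{\eta,\delta_1}\nu(k+1)}m^{\kappa,g+\delta_1/2}(k)$, which gives the claim for small $\nu$.\qed

\end{document}
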